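\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bD}{{\mathbb{D}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\aB}{{\mathcal{B}}}
\newcommand{\aO}{{\mathcal{O}}}
\newcommand{\aR}{{\mathcal{R}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\Db}{D^{b}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{boc}{Bondal--Orlov Conjecture}
\newtheorem*{main-l}{Localization Theorem}
\newtheorem*{main-d}{D\'{e}vissage Theorem}
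\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@thm\makeatother
\newcommand{\term}[1]{\textit{#1}}

\begin{document}

\title[The localization sequence for a resolution]%
{The localization sequence for a resolution of rational log canonical
singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the localization conjecture of Bondal and Orlov for complex
varieties with rational singularities of log canonical type, a class that
contains all klt singularities and all Gorenstein rational singularities.
For a resolution $\pi\colon Y\to X$ of such a variety, $\Db(X)$ is the
Verdier quotient of $\Db(Y)$ by the kernel of $\pi_{*}$, and so there is a
cofiber sequence $K(\Ker\pi_{*})\to K(Y)\to K'(X)$.  The proof rests on a
d\'{e}vissage theorem that reduces the property of being a localization to
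a lifting problem for the Postnikov sections of the derived fibers of $\pi$.
\end{abstract}

\maketitle

\section*{Introduction}

A localization sequence in algebraic $K$-theory is built in two steps.  One
shows that a functor is a localization, meaning that its target is the
quotient of its source by the acyclic objects, and then one studies the
acyclic objects.  Blumberg and Mandell \cite{BM} obtain the sequence
$K(\bZ)\to K(ku)\to K(KU)$ in this way.  For them the first step is easy,
because the Bott element is inverted by a telescope.  Their work lies in the
second step, which is a d\'{e}vissage along Postnikov towers.  That step is
now well understood, through the theorem of the heart and its refinements
\cite{Barwick,BL,EfHeart}.

The first step is much less well understood.  When a functor is not given by
a telescope, there is no formal reason for it to have enough finite acyclic
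objects.  For the chromatic tower studied by Waldhausen \cite{Wald} this is
the telescope conjecture, which is false \cite{BHLS}.  In algebraic geometry
the basic example is the direct image along a resolution of singularities.
We write $\Db(X)$ for the bounded derived category of coherent sheaves and
$K'(X)$ for its $K$-theory.  Bondal and Orlov \cite{BO} proposed the
following as part of a derived approach to the minimal model program.

\begin{boc}
Let $X$ be a complex variety with rational singularities and let
$\pi\colon Y\to X$ be a resolution.  Then the derived direct image induces an
equivalence
\[
\Db(Y)/\Ker\pi_{*}\longrightarrow \Db(X).
\]
\end{boc}

The difficulty is that the adjoints of $\pi_{*}$ do not preserve bounded
complexes.  The inverse image of a non-perfect complex typically has an
infinite Postnikov tower, and truncating the tower changes the direct image.

The conjecture is known when the fibers of $\pi$ have dimension at most one
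\cite{BKS}.  Efimov \cite{Ef} proved it under a vanishing hypothesis on all
powers of the ideal of the exceptional locus, which holds for suitable cones;
see also \cite{KS}, and see \cite{PS} for results on quotient singularities.
For arbitrary rational singularities, Mauri and Shinder \cite{MS} used Hodge
theory to show that the image of $\pi_{*}$ generates $\Db(X)$.  Their theorem
does not address full faithfulness.  The survey \cite{EfSurvey} discusses the
problem, and the example of \cite{Frolov} shows that homological smoothness
alone does not supply finite acyclic objects.

We say that a normal variety is of \term{log canonical type} if it is covered
by open sets $U$ that carry an effective $\bQ$-divisor $\Delta$ with
$(U,\Delta)$ log canonical.  We call a proper map $\pi\colon Y\to X$
\term{acyclic} if $\aO_{X}\to\pi_{*}\aO_{Y}$ is an isomorphism in the derived
category.  For a closed subset $V\subset X$, we write $\Db_{V}(X)$ and
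$\Db_{V}(Y)$ for the categories of complexes supported on $V$ and on
$\pi^{-1}(V)$.  Our main result is the following.

\begin{main-l}
Let $X$ be a complex variety with rational singularities of log canonical
type.  Let $\pi\colon Y\to X$ be a resolution, or more generally an acyclic
map from a variety with rational singularities.  Then for every closed subset
$V\subset X$, the functor $\pi_{*}\colon\Db_{V}(Y)\to\Db_{V}(X)$ is a Verdier
localization.  In particular, $\Db(Y)/\Ker\pi_{*}\simeq\Db(X)$, the category
$\Ker\pi_{*}$ has no negative $K$-groups, and
\[
K(\Ker\pi_{*})\to K'(Y)\to K'(X)\to\Sigma K(\Ker\pi_{*})
\]
is a cofiber sequence of spectra.
\end{main-l}

There is no restriction on the dimension of $X$, of its singular locus, or of
the fibers of $\pi$.  Since klt singularities are rational, the theorem proves
the conjecture for all klt singularities.  These include terminal, canonical,
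quotient and toric singularities, and also all Gorenstein rational
singularities \cite[5.22, 5.24]{KM}.  The theorem also applies to every
divisorial or flipping contraction of a klt pair, since such a contraction is
acyclic and its target locally carries a klt boundary.

The proof uses Postnikov d\'{e}vissage for the first step rather than the
second.  For a point $x\in X$ with residue field $\kappa(x)$, let
$Y_{x}=Y\times_{X}\Spec\aO_{X,x}$.  The derived inverse image
$\pi^{*}\kappa(x)$ on $Y_{x}$ is the structure sheaf of the derived fiber.

\begin{main-d}
Let $\pi\colon Y\to X$ be an acyclic map of separated schemes of finite type
over a field.  The following are equivalent.
\begin{enumerate}
\item For every closed subset $V\subset X$, the functor
$\pi_{*}\colon\Db_{V}(Y)\to\Db_{V}(X)$ is a Verdier localization.
\item For every point $x\in X$ and every $N$, the map from $\pi^{*}\kappa(x)$
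to its $N$-th Postnikov section factors through a complex $E\in\Db(Y_{x})$,
supported on the closed fiber, for which $\kappa(x)\to\pi_{*}E$ is an
isomorphism.
\end{enumerate}
\end{main-d}

We construct the complexes $E$ by cutting off a free resolution of
$\kappa(x)$ along a filtration of $\aO_{Y}$ by ideals, instead of by
homological degree.  If the ideals have no higher cohomology, this leaves the
direct image unchanged.  The idea that such vanishing should force a
localization is Efimov's \cite{Ef}, for the powers of a single ideal.  We
allow more general filtrations, and we obtain a suitable one at every point
from the minimal model program.  For klt singularities that construction is
close to the plt blow-ups of \cite{Xu}.

We do not settle the conjecture for rational singularities that are not of
log canonical type.  For those, the D\'{e}vissage Theorem reduces it to a
question about one complex at each point.

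\section{The Main Argument}\label{secmain}

This section derives the two theorems of the introduction from five
statements that are proved in the later sections.

All schemes are noetherian, separated and of finite dimension.  All functors
between derived categories are derived, and we work in the stable
$\infty$-categories, so that fibers and cofibers are functorial.  Complexes
are indexed homologically, and $\tau_{\leq N}$ is the Postnikov section that
discards the homology sheaves $H_{i}$ for $i>N$.

Let $\pi\colon Y\to X$ be acyclic and let $M\in\Db(X)$.  The complex
$\pi^{*}M$ has coherent homology sheaves, which vanish in low degrees but
usually not in high degrees.  By the projection formula,
$M\to\pi_{*}\pi^{*}M$ is an isomorphism.  Acyclicity is preserved by flat base
change, and in particular by passage to $\Spec\aO_{X,x}$.

\begin{defn}\label{deflift}
Let $V\subset X$ be closed, let $M\in\Db_{V}(X)$, and let $G\in\Db(Y)$.  A
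\term{$V$-lift} of a map $\phi\colon M\to\pi_{*}G$ consists of a map
$f\colon E\to G$ with $E\in\Db_{V}(Y)$ and an isomorphism
$\iota\colon M\to\pi_{*}E$ with $\pi_{*}(f)\circ\iota\simeq\phi$.  We say that
$M$ is \term{$V$-liftable} if every such $\phi$, for every $G$, has a
$V$-lift.  When $X$ is the spectrum of a local ring and $V$ is its closed
point, we just say \term{liftable}.
\end{defn}

A $V'$-liftable complex is $V$-liftable whenever $V'\subset V$.  Every map
from $\pi^{*}M$ to a bounded complex factors through some Postnikov section.
It follows that $M$ is $V$-liftable if and only if each of the maps
\begin{equation}\label{eqeta}
\eta_{N}\colon M\longrightarrow\pi_{*}\tau_{\leq N}\pi^{*}M
\end{equation}
has a $V$-lift.  Note that $\tau_{\leq N}\pi^{*}M$ lies in $\Db_{V}(Y)$.  In
these terms, the second condition of the D\'{e}vissage Theorem says that
$\kappa(x)$ is liftable for $Y_{x}\to\Spec\aO_{X,x}$.  We prove the next two
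theorems in Section~\ref{seclift}.

\begin{thm}\label{thmcrit}
The functor $\pi_{*}\colon\Db_{V}(Y)\to\Db_{V}(X)$ is a Verdier localization
if and only if every object of $\Db_{V}(X)$ is $V$-liftable.
\end{thm}

\begin{thm}\label{thmglobal}
Suppose that $X$ is of finite type over a field and that $\kappa(x)$ is
liftable for every $x\in X$.  Then for every closed $V\subset X$, every object
of $\Db_{V}(X)$ is $V$-liftable.
\end{thm}

Together they show that the second condition of the D\'{e}vissage Theorem
implies the first.  Conversely, assume the first, and let $V$ be the closure
of a point $x$ with its reduced structure.  By Theorem~\ref{thmcrit}, the maps
\eqref{eqeta} for $M=\aO_{V}$ have $V$-lifts.  Localizing them at $x$ shows
that $\kappa(x)$ is liftable.  This proves the D\'{e}vissage Theorem.

We turn to the Localization Theorem.  Residue fields will be lifted by means
of the following structure.

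\begin{defn}\label{deffilt}
Let $(R,\fm,\kappa)$ be a local ring and let $\pi\colon Y\to\Spec R$ be
acyclic.  An \term{acyclic filtration} on $Y$ is a sequence of coherent ideals
$\aO_{Y}=I_{0}\supset I_{1}\supset\dotsb$ with $I_{m}I_{n}\subset I_{m+n}$
such that:
\begin{enumerate}
\item $H^{i}(Y,I_{n})=0$ for all $i>0$ and all $n$;
\item the ideals $\fa_{n}=H^{0}(Y,I_{n})$ of $R$ satisfy $\fa_{1}=\fm$, and
$\bigoplus_{n\geq0}\fa_{n}$ is a finitely generated $R$-algebra;
\item for every $m$ there is an $n$ with $I_{n}\subset\fm^{m}\aO_{Y}$.
\end{enumerate}
\end{defn}

The next theorem is proved in Section~\ref{seccut}.  It needs no hypothesis on
the characteristic or on the singularities of $Y$.

\begin{thm}\label{thmcut}
If $Y$ admits an acyclic filtration, then $\kappa$ is liftable.
\end{thm}

The birational geometry enters only through the following theorem, proved in
Section~\ref{secmmp}.

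\begin{thm}\label{thmmmp}
Let $X$ be a complex variety with rational singularities of log canonical
type, and let $x\in X$ be a point of codimension at least two.  After
replacing $X$ by an affine neighborhood of $x$, there is a projective
resolution $W\to X$ such that $W_{x}$ admits an acyclic filtration.
\end{thm}

The resolution $W$ depends on $x$.  To compare it with the given $Y$ we use
the following proposition, proved in Section~\ref{seclift}.

\begin{prop}\label{propchange}
Let $(R,\fm,\kappa)$ be a local ring, and let $h\colon Y'\to Y$ and
$\pi\colon Y\to\Spec R$ be acyclic.
\begin{enumerate}
\item If $\kappa$ is liftable for $\pi h$, then it is liftable for $\pi$.
\item If $\kappa$ is liftable for $\pi$ and $Y$ is regular, then $\kappa$ is
liftable for $\pi h$.
\end{enumerate}
\end{prop}

Now let $\pi\colon Y\to X$ be as in the Localization Theorem, and let
$x\in X$.  We must show that $\kappa(x)$ is liftable.  If $X$ is regular at
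$x$, then $\pi^{*}\kappa(x)$ is bounded and serves as $E$.  Otherwise $x$ has
codimension at least two, because $X$ is normal.  Shrink $X$ and choose $W$ as
in Theorem~\ref{thmmmp}.  By Theorem~\ref{thmcut}, $\kappa(x)$ is liftable
for $W$.

Choose a resolution $W'\to Y$, with $W'$ projective over $X$, such that the
rational map $h\colon W'\dashrightarrow W$ is a morphism.  The map $W'\to Y$
is acyclic because $Y$ has rational singularities.

The map $h$ is acyclic as well.  If $\pi$ is birational, then $h$ is a proper
birational map of smooth varieties, and this is classical.  In general,
$W'\to X$ is acyclic, so the geometric generic fiber of $h$ is connected and
has $H^{i}(\aO)=0$ for $i>0$.  By a theorem of Koll\'{a}r
\cite[7.1]{Kollar}, a surjective map of smooth projective varieties with such
a generic fiber is acyclic.  We apply this to a smooth projective
compactification of $h$.

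Proposition~\ref{propchange} now shows that $\kappa(x)$ is liftable for $W'$,
and then for $Y$.  The D\'{e}vissage Theorem gives the first assertion of the
Localization Theorem.

Nonconnective $K$-theory takes Verdier sequences to cofiber sequences, and the
spectra $K'(Y)$ and $K'(X)$ are connective \cite{Schlichting}.  The map
$K'_{0}(Y)\to K'_{0}(X)$ is onto because $\pi_{*}$ is essentially surjective.
Hence $K(\Ker\pi_{*})$ is connective, and the Localization Theorem follows.

\section{Liftable Complexes and the Proof of Theorems~\ref{thmcrit}
and~\ref{thmglobal}}\label{seclift}

The arguments in this section are formal.  We fix an acyclic map
$\pi\colon Y\to X$ and a closed subset $V\subset X$.  Theorem~\ref{thmcrit} is
a form of the calculus of fractions.

\begin{proof}[Proof of Theorem~\ref{thmcrit}]
Suppose that every object of $\Db_{V}(X)$ is $V$-liftable.  Taking $G=0$ shows
that $\pi_{*}$ is essentially surjective.  Given $F,G\in\Db_{V}(Y)$ and
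$\phi\colon\pi_{*}F\to\pi_{*}G$, choose a $V$-lift
$(s,f)\colon E\to F\oplus G$ of $(\id,\phi)$.  Then $\pi_{*}s$ is an
isomorphism, and $\pi_{*}$ takes the fraction $fs^{-1}$ to $\phi$.  So the
functor induced on the Verdier quotient is full.  A full exact functor that
kills no nonzero object is faithful, and therefore this functor is an
equivalence.

Conversely, suppose that $\pi_{*}$ is a Verdier localization, and let
$M\in\Db_{V}(X)$.  Write $M\cong\pi_{*}F$ with $F\in\Db_{V}(Y)$.  Then
$\eta_{N}$ is the image of a fraction
$F\leftarrow E\to\tau_{\leq N}\pi^{*}M$ in $\Db_{V}(Y)$, and this fraction is
a $V$-lift.
\end{proof}

For Theorem~\ref{thmglobal} we need to know how lifts behave in cofiber
sequences.

\begin{lem}\label{lemcof}
Let $M'\to M\to M''$ be a cofiber sequence in $\Db_{V}(X)$ and let
$\phi\colon M''\to\pi_{*}G$.  Suppose that $M'$ is $V$-liftable and that the
composite $M\to\pi_{*}G$ has a $V$-lift.  Then $\phi$ has a $V$-lift.  In
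particular, the $V$-liftable objects are closed under shifts and cofibers.
\end{lem}

\begin{proof}
Let $f\colon E\to G$ be a $V$-lift of the composite.  We get a map of cofiber
sequences from $M'\to M\to M''$ to
\[
\pi_{*}\fib(f)\to\pi_{*}E\to\pi_{*}G
\]
that is an isomorphism in the middle and $\phi$ on the right.  Choose a
$V$-lift $E'\to\fib(f)$ of the map on the left.  The induced map
$\cofib(E'\to E)\to G$ is a $V$-lift of $\phi$.
\end{proof}

When $X$ is of finite type over a field, Grothendieck duality gives
anti-equivalences $\bD$ of $\Db(X)$ and of $\Db(Y)$.  They preserve supports
and satisfy $\bD\pi_{*}\simeq\pi_{*}\bD$.

\begin{lem}\label{lemfib}
Let $X$ be of finite type over a field, and let $M'\to M\to M''$ be a cofiber
sequence in $\Db_{V}(X)$ with $\bD M''$ $V$-liftable.  If
$\phi\colon M\to\pi_{*}G$ has a $V$-lift, then so does its restriction to
$M'$.
\end{lem}

\begin{proof}
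Let $E\to G$ be a $V$-lift of $\phi$, and identify $M$ with $\pi_{*}E$.  The
dual of $M\to M''$ is a map $\bD M''\to\pi_{*}\bD E$, which has a $V$-lift
$E_{1}\to\bD E$.  Dualizing again gives a map $E\to\bD E_{1}$ whose direct
image is isomorphic to $M\to M''$ under $M$.  Its fiber, mapped to $G$ through
$E$, is the required lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmglobal}]
We use noetherian induction on $V$, the empty case being trivial.  Let $x$ be
the generic point of a component of $V$.  Let $\aB\subset\Db_{V}(X)$ be the
subcategory of complexes whose stalk at $x$ is zero.  Each of these is
supported on a proper closed subset of $V$, and so is $V$-liftable by the
inductive hypothesis.  Also, $\aB$ is stable under $\bD$.

Put $R=\aO_{X,x}$, with maximal ideal $\fm$.  The restriction functors
\[
\Db_{V}(X)\to\Db_{\fm}(\Spec R),\qquad \Db_{V}(Y)\to\Db_{\fm}(Y_{x})
\]
are Verdier localizations, the first with kernel $\aB$.  Indeed, each of these
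four categories is the bounded derived category of the coherent sheaves with
the given support \cite[1.15]{Keller}.  On these abelian categories the
restriction functors are Serre quotients, and bounded derived categories
commute with Serre quotients \cite[3.2]{Miyachi}.

Let $M\in\Db_{V}(X)$, let $G=\tau_{\leq N}\pi^{*}M$, and let
$\phi=\eta_{N}\colon M\to\pi_{*}G$.  The stalk $M_{x}$ is a finite extension
of shifts of $\kappa(x)$, so it is liftable by Lemma~\ref{lemcof}.  By the
calculus of fractions on $Y$, a lift of $\phi_{x}$ is the restriction of a map
$f\colon E\to G$ in $\Db_{V}(Y)$.  Thus $M$ and $\pi_{*}E$ are isomorphic over
$\pi_{*}G$ in $\Db_{V}(X)/\aB$.  By the calculus of fractions on $X$, there
are maps
\[
M\xleftarrow{\ a\ }M_{1}\xrightarrow{\ b\ }\pi_{*}E
\]
with cofibers in $\aB$ and with $\phi a\simeq\pi_{*}(f)b$.

The map $\pi_{*}f$ has a $V$-lift, namely $f$.  By Lemma~\ref{lemfib}, so does
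$\pi_{*}(f)b\simeq\phi a$.  Lemma~\ref{lemcof}, applied to
$\fib(a)\to M_{1}\to M$, now shows that $\phi$ has a $V$-lift.
\end{proof}

We finish the section with the comparison between different sources.

\begin{proof}[Proof of Proposition~\ref{propchange}]
For the first part, let $\phi\colon\kappa\to\pi_{*}G$, where $H_{i}G=0$ for
$i>b$.  Put $G'=\tau_{\leq N}h^{*}G$.  We have $h_{*}h^{*}G\cong G$, and
$h_{*}$ has finite cohomological dimension.  So for large $N$ the composite
\[
G\to h_{*}G'\to\tau_{\leq b}h_{*}G'
\]
is an isomorphism, and $G\to h_{*}G'$ has a retraction $r$.  Choose a lift
$E'\to G'$ of the composite $\kappa\to\pi_{*}G\to\pi_{*}h_{*}G'$.  Then
$h_{*}E'\to h_{*}G'\xrightarrow{r}G$ is a lift of $\phi$.

For the second part, let $\phi\colon\kappa\to\pi_{*}h_{*}G'$, and choose a
lift $E\to h_{*}G'$ for $\pi$.  Since $Y$ is regular, $E$ is perfect, and so
$h^{*}E$ is bounded.  Since $h_{*}h^{*}E\cong E$, the adjoint map
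$h^{*}E\to G'$ is a lift for $\pi h$.
\end{proof}

\section{Filtered Resolutions and the Proof of
Theorem~\ref{thmcut}}\label{seccut}

Fix $\pi\colon Y\to\Spec R$ and an acyclic filtration $I_{n}$.  We set
$I_{n}=\aO_{Y}$ and $\fa_{n}=R$ for $n\leq0$.  Then
$\fa_{m}I_{n}\subset I_{m+n}$ for all integers $m$ and $n$, and
$\fm^{n}\aO_{Y}\subset I_{n}$ for $n\geq0$.

We start from a free resolution of $\kappa$ that is adapted to the ideals
$\fa_{n}$.

\begin{lem}\label{lemres}
There is a resolution $(F,\partial)$ of $\kappa$ by finitely generated free
$R$-modules, with bases $e_{ij}$ of $F_{i}$ and integers $d_{ij}\geq i$, such
that:
\begin{enumerate}
\item the coefficient of $e_{i-1,l}$ in $\partial e_{ij}$ lies in
$\fa_{d_{ij}-d_{i-1,l}}$;
\item for each $n\geq1$, the subcomplex $F(n)\subset F$ with terms
$F(n)_{i}=\bigoplus_{j}\fa_{n-d_{ij}}e_{ij}$ is exact.
\end{enumerate}
\end{lem}

\begin{proof}
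Let $\aR=\bigoplus_{n\in\bZ}\fa_{n}$ be the extended Rees algebra, and let $t$
be the element $1$ in degree $-1$.  The ring $\aR$ is noetherian and has a
unique maximal homogeneous ideal.  Hence finitely generated graded
$\aR$-modules have minimal graded free resolutions \cite[\S1.5]{BH}.  The
quotient $\aR/t$ is non-negatively graded, with $\kappa$ in degree zero.

Let $\widetilde\kappa$ be the quotient of $\aR$ by the ideal generated by the
elements of positive degree.  Since $\fa_{1}=\fm$, this module is $\kappa$ in
each degree $n\leq0$ and is zero in positive degrees.  Let $P$ be its minimal
resolution, with $P_{i}$ free on generators $e_{ij}$ of degree $d_{ij}$.

Multiplication by $t$ is injective on $\aR$ and on $\widetilde\kappa$.
Therefore $P/t$ is the minimal resolution of $\kappa$ over $\aR/t$, which
gives $d_{ij}\geq i$.  Let $F$ be the degree zero part of $P$.  It is a free
resolution of $\kappa$ over $R$ and satisfies the first condition.  For
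$n\geq1$, multiplication by $t^{n}$ identifies the degree $n$ part of $P$ with
$F(n)$.  This is exact because $\widetilde\kappa$ vanishes in degree $n$.
\end{proof}

The complex $C=F\otimes_{R}\aO_{Y}$ represents $\pi^{*}\kappa$.  For $n\geq1$,
define
\[
J(n)_{i}=\bigoplus_{j}I_{n-d_{ij}}e_{ij}\subset C_{i},\qquad E(n)=C/J(n).
\]
By the first condition of Lemma~\ref{lemres}, the $J(n)$ form a decreasing
sequence of subcomplexes of $C$.

\begin{lem}\label{lemEn}
The complex $E(n)$ is a bounded complex of coherent sheaves supported on the
closed fiber, and $\kappa\cong\pi_{*}C\to\pi_{*}E(n)$ is an isomorphism.
\end{lem}

\begin{proof}
The terms of $E(n)$ are finite sums of the sheaves $\aO_{Y}/I_{n-d_{ij}}$.
These are killed by $\fm^{n}$, and they vanish for $i\geq n$ because
$d_{ij}\geq i$.  The terms of $J(n)$ have no higher cohomology, and $Y$ has
finite cohomological dimension.  So $\pi_{*}J(n)$ is computed by the complex
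of global sections.  This complex is $F(n)$, which is exact.
\end{proof}

It remains to see that the complexes $E(n)$ approximate the Postnikov tower
of $C$.

\begin{lem}\label{lemprozero}
For all $i$ and $n$ there is an $n'\geq n$ such that
$H_{i}J(n')\to H_{i}J(n)$ is zero.
\end{lem}

\begin{proof}
Let $Z_{i}\subset C_{i}$ be the sheaf of cycles.  Every element of $\fm$ acts
null-homotopically on $F$, and hence on $C$.  Thus
$\fm Z_{i}\subset\partial C_{i+1}$.  By the Artin--Rees lemma there is an $m$
with $Z_{i}\cap\fm^{m}C_{i}\subset\fm^{n+1}Z_{i}$.  By the third condition of
Definition~\ref{deffilt}, there is an $n'\geq n$ with
$J(n')_{i}\subset\fm^{m}C_{i}$.  Then
\[
Z_{i}\cap J(n')_{i}\subset\fm^{n+1}Z_{i}\subset\partial(\fm^{n}C_{i+1})
\subset\partial J(n)_{i+1}.\qedhere
\]
\end{proof}

Now let $G\in\Db(Y)$ and choose $b\geq0$ with $H_{i}G=0$ for $i>b$.  Let
$C\to G$ be any map in the derived category.  By Lemma~\ref{lemprozero} we can
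choose $n_{0}\leq\dotsb\leq n_{b+1}$ such that each map
$J(n_{r+1})\to J(n_{r})$ is zero on $H_{i}$ for $0\leq i\leq b$.  For such
$i$, the induced map $\tau_{\geq i}J(n_{r+1})\to\tau_{\geq i}J(n_{r})$ factors
through $\tau_{\geq i+1}J(n_{r})$.  Hence $J(n_{b+1})\to J(n_{0})$ factors as
\[
J(n_{b+1})\to\tau_{\geq1}J(n_{b})\to\tau_{\geq2}J(n_{b-1})\to\dotsb
\to\tau_{\geq b+1}J(n_{0})\to J(n_{0}).
\]
Every map $\tau_{\geq b+1}J(n_{0})\to G$ is null.  It follows that $C\to G$
vanishes on $J(n_{b+1})$, and so factors through $E(n_{b+1})$.  By
Lemma~\ref{lemEn}, the resulting map $E(n_{b+1})\to G$ is a lift of the
adjoint map $\kappa\to\pi_{*}G$.  This proves Theorem~\ref{thmcut}.

\section{The Proof of Theorem~\ref{thmmmp}}\label{secmmp}

We first use the minimal model program to find a divisor over $x$ whose
negative is ample.  We then prove that the ideals defined by its multiples
have no higher cohomology.

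We follow the terminology of \cite{KM}, except that $a(F,\Gamma)$ denotes the
\emph{log} discrepancy of a divisor $F$ with respect to $(X,\Gamma)$.  We
write $\{L\}=L-\fl{L}$.  A \term{boundary} is a $\bQ$-divisor with
coefficients in $[0,1]$.  Besides the negativity lemma \cite[3.39]{KM} and the
relative Kawamata--Viehweg vanishing theorem \cite[1-2-3]{KMM}, we use the
following results about quasi-projective complex varieties.

\begin{enumerate}
\item[(A)] \emph{Log canonical models} \cite[1.1, 2.2]{OX}.  Let $\Gamma$ be a
boundary on a normal variety $X$ with $K_{X}+\Gamma$ $\bQ$-Cartier, and let
$W_{0}\to X$ be a log resolution.  Then there is a projective birational map
$f\colon Z\to X$, with $Z$ normal, such that every divisor on $Z$ appears on
$W_{0}$ and the following holds.  If $\Gamma_{Z}$ is the strict transform of
$\Gamma$ plus the reduced exceptional divisor, then $(Z,\Gamma_{Z})$ is log
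canonical and $K_{Z}+\Gamma_{Z}$ is $f$-ample.  (Here $Z$ is the relative log
canonical model of $W_{0}$ with the analogous boundary.)

\item[(B)] \emph{Dlt modifications} (Hacon; see \cite[3.1]{KK}).  For a log
canonical pair $(Z,B_{Z})$ there is a projective birational map
$g\colon Z'\to Z$, with $Z'$ $\bQ$-factorial, such that $(Z',B')$ is dlt and
$K_{Z'}+B'=g^{*}(K_{Z}+B_{Z})$.  Here $B'$ is the strict transform of $B_{Z}$
plus the reduced exceptional divisor.

\item[(C)] A dlt pair has a projective log resolution whose exceptional
divisors all have positive log discrepancy (Szab\'{o}; see \cite[2.44]{KM}).

\item[(D)] \emph{Torsion-freeness} (Koll\'{a}r, Ambro, Fujino; see
\cite[6.3]{Fujino}).  Let $\Theta$ be a boundary with simple normal crossing
support on a smooth variety $W$, and let $q\colon W\to T$ be projective.  Let
$M$ be a divisor such that $M-(K_{W}+\Theta)$ is $q$-semiample.  Then every
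associated point of $R^{i}q_{*}\aO_{W}(M)$ is the generic point of the image
of a stratum of $\fl{\Theta}$.  The \term{strata} are $W$ and the irreducible
components of intersections of components of $\fl{\Theta}$.

\item[(E)] On the underlying variety of a klt pair, the sheaf associated to a
$\bQ$-Cartier Weil divisor is Cohen--Macaulay \cite[5.25]{KM}.
\end{enumerate}

Let $X$ and $x$ be as in Theorem~\ref{thmmmp}.  We may assume that $X$ is
affine and that $(X,\Delta)$ is log canonical.  Let $V$ be the closure of $x$,
and let $\fp$ be its ideal.

\begin{lem}\label{lemmodel}
After shrinking $X$ around $x$, there are a log canonical pair $(X,B)$ and a
projective birational map $f\colon Z\to X$, with $Z$ normal, such that:
\begin{enumerate}
\item every $f$-exceptional divisor $F$ dominates $V$ and has $a(F,B)=0$;
\item the divisor $D_{Z}=\sum_{F}\ord_{F}(\fp)F$, summed over the
$f$-exceptional divisors, is $\bQ$-Cartier and has support $f^{-1}(V)$;
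\item $-D_{Z}$ is $f$-ample.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_{0}\to X$ be a log resolution of $\Delta$ and $\fp$, and write
$\fp\aO_{W_{0}}=\aO(-P)$.  The components of $P$ are exceptional, because $V$
has codimension at least two.  After shrinking $X$, we may assume that they
all dominate $V$.  Let $c\geq0$ be the minimum of
$a(F,\Delta)/\ord_{F}(\fp)$ over the components $F$ of $P$.

Choose an integer $m>c+1$, and put $H=\frac1m(H_{1}+\dotsb+H_{m})$, where the
$H_{i}$ are the divisors of general linear combinations of a set of generators
of $\fp$.  By Bertini's theorem, $W_{0}$ is a log resolution of $\Delta+H$,
and $\ord_{F}H=\ord_{F}(\fp)$ for every exceptional divisor $F$ on $W_{0}$.
Hence the pair $(X,B)$ with $B=\Delta+cH$ is log canonical, and some component
$F$ of $P$ has $a(F,B)=0$.

Let $\Gamma=B+\epsilon H$ for a small rational $\epsilon>0$.  Then $\Gamma$ is
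a boundary.  The divisors on $W_{0}$ with $a(F,\Gamma)<0$ are exactly the
components of $P$ with $a(F,B)=0$.  In particular, $(X,\Gamma)$ is not log
canonical.

Apply (A) to $\Gamma$, and write
\[
f^{*}(K_{X}+\Gamma)=K_{Z}+\Gamma_{Z}+Q,\qquad Q=-\sum_{F}a(F,\Gamma)F,
\]
the sum being over the $f$-exceptional divisors.  Then $-Q$ is $f$-ample, so
$Q$ is effective by the negativity lemma.  Every $f$-exceptional divisor is
covered by contracted curves.  These are negative on $Q$, so the divisor lies
in $\Supp Q$.  Thus every $f$-exceptional divisor $F$ has $a(F,\Gamma)<0$.
Since $F$ appears on $W_{0}$, it is a component of $P$ with $a(F,B)=0$, and
$a(F,\Gamma)=-\epsilon\ord_{F}(\fp)$.  This gives the first assertion and
shows that $Q=\epsilon D_{Z}$, which gives the third.

Finally, $Q\neq0$ because $(X,\Gamma)$ is not log canonical.  So $\Supp D_{Z}$
maps onto $V$.  By the negativity lemma, it contains every fiber that it
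meets.
\end{proof}

Let $B_{Z}$ be the strict transform of $B$ plus the reduced exceptional
divisor of $f$.  By the lemma, $K_{Z}+B_{Z}=f^{*}(K_{X}+B)$, so $(Z,B_{Z})$ is
log canonical.  Choose $g\colon Z'\to Z$ and $B'$ as in (B), and then choose a
log resolution $h\colon W\to Z'$ of $(Z',B')$ as in (C).  Put
\[
\rho=fgh,\qquad D'=g^{*}D_{Z},\qquad D=h^{*}D',\qquad
K_{W}+B_{W}=\rho^{*}(K_{X}+B).
\]
We record three facts.
\begin{itemize}
\item Every component of $D'$ is exceptional over $X$, and so has coefficient
one in $B'$.
\item Every $h$-exceptional divisor has coefficient less than one in $B_{W}$.
\item The $h$-exceptional divisors and the components of $B_{W}$ and $D$ form
a simple normal crossing divisor, and $\Supp D=\rho^{-1}(V)$.
\end{itemize}
We show that the ideals
\[
I_{n}=\aO_{W}(-\ce{nD})
\]
restrict to an acyclic filtration on $W_{x}$.

The formal conditions are quickly checked.  We have
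$I_{m}I_{n}\subset I_{m+n}$, because $\ce{mD}+\ce{nD}\geq\ce{(m+n)D}$.  Since
$D$ is the pullback of $D_{Z}$, we have
$H^{0}(W,I_{n})=H^{0}(Z,\aO_{Z}(-nD_{Z}))$.  These ideals form a finitely
generated algebra, because $-D_{Z}$ is $f$-ample.  For $n=1$ we get the
functions $s$ with $\ord_{F}(s)\geq\ord_{F}(\fp)$ for every $f$-exceptional
$F$, and these are exactly the elements of $\fp$.  The third condition of
Definition~\ref{deffilt} holds because $\Supp D=\rho^{-1}(V)$.

It remains to prove that $R^{i}\rho_{*}I_{n}=0$ for $i>0$.  For $n=0$ this is
the assumption that $X$ has rational singularities.  Fix $n\geq1$ and put
$L=-nD'$, so that $I_{n}=\aO_{W}(\fl{h^{*}L})$.  In the next two lemmas
$h_{*}$ is the derived direct image, as always.

\begin{lem}\label{lempush}
We have $h_{*}I_{n}\cong\aO_{Z'}(\fl{L})$.
\end{lem}

\begin{proof}
The divisor $\{L\}$ is supported on $\fl{B'}$, and $(Z',B')$ is
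$\bQ$-factorial and dlt.  So $(Z',\{L\})$ is klt.  Write
$h^{*}(K_{Z'}+\{L\})=K_{W}+\Lambda$, where $\Lambda$ has coefficients less
than one, and put $N=K_{W}+\ce{-h^{*}L}$.  Then
\[
\fl{h^{*}(K_{Z'}-\fl{L})}=K_{W}+\fl{\Lambda-h^{*}L}\leq N,
\]
and the pushforward of the divisor $N$ is $K_{Z'}-\fl{L}$.  Hence the
underived direct image of $\aO_{W}(N)$ is $\aO_{Z'}(K_{Z'}-\fl{L})$.  The
higher direct images vanish by the Kawamata--Viehweg theorem.

By (E), the sheaves $\aO_{Z'}$ and $\aO_{Z'}(K_{Z'}-\fl{L})$ are
Cohen--Macaulay.  Since $I_{n}=\aO_{W}(K_{W}-N)$, Grothendieck duality gives
\[
h_{*}I_{n}\cong
R\mathcal{H}om\bigl(\aO_{Z'}(K_{Z'}-\fl{L}),\,\omega_{Z'}\bigr)
\cong\aO_{Z'}(\fl{L}).\qedhere
\]
\end{proof}

The torsion-freeness theorem does not apply to $I_{n}$ directly.  We therefore
replace $I_{n}$ by a line bundle that has the same direct image and to which
it does apply.  Let $S$ be the sum of the divisors that have coefficient one
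in $B_{W}$ and are not contained in $\Supp D$.  For a small rational
$\delta>0$, put
\[
M=S-\fl{B_{W}+(n-\delta)D},\qquad \Theta=S+\{B_{W}+(n-\delta)D\}.
\]
Then $\Theta$ is a boundary with simple normal crossing support,
$\fl{\Theta}=S$, and
\[
M-(K_{W}+\Theta)=-\rho^{*}(K_{X}+B)-(n-\delta)D.
\]
The right side is the pullback of an $f$-ample divisor on $Z$.  So it is both
$\rho$-semiample and $h$-semiample, and (D) applies to both $\rho$ and $h$.

\begin{lem}\label{lemM}
We have $h_{*}\aO_{W}(M)\cong\aO_{Z'}(\fl{L})$.
\end{lem}

\begin{proof}
We claim that $M-\fl{h^{*}L}$ is effective and $h$-exceptional.  Consider a
prime divisor on $W$ with coefficient $b$ in $B_{W}$ and coefficient $d$ in
$D$.  Its coefficient in $\fl{h^{*}L}$ is $-\ce{nd}$.
\begin{itemize}
\item If it is not $h$-exceptional and $d>0$, then $b=1$.  Its coefficient in
$M$ is $-\fl{1+(n-\delta)d}$, which equals $-\ce{nd}$ for small $\delta$.
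\item If it is not $h$-exceptional and $d=0$, then $0\leq b\leq1$, and its
coefficient in $M$ is zero.
\item If it is $h$-exceptional, then $b<1$.  Its coefficient in $M$ is
$-\fl{b+(n-\delta)d}$, which is at least $-\ce{nd}$.
\end{itemize}
This proves the claim, and it follows that the underived direct image of
$\aO_{W}(M)$ is $\aO_{Z'}(\fl{L})$.

No component of $S$ is $h$-exceptional.  By the normal crossing condition, no
stratum of $S$ lies in the exceptional locus of $h$.  So $h$ is an isomorphism
over the generic point of the image of each stratum.  By (D), the sheaves
$R^{i}h_{*}\aO_{W}(M)$ with $i>0$ have no associated points, and so they
vanish.
\end{proof}

By Lemmas~\ref{lempush} and~\ref{lemM}, we have
$R^{i}\rho_{*}I_{n}\cong R^{i}\rho_{*}\aO_{W}(M)$ for all $i$.  Let $i>0$.
The sheaf on the left is supported on $V$, because $I_{n}=\aO_{W}$ away from
$\rho^{-1}(V)$ and $X$ has rational singularities.  On the other hand, $S$ and
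$D$ have no common component.  By the normal crossing condition, no stratum of
$S$ lies in $\Supp D=\rho^{-1}(V)$.  By (D), the sheaf on the right has no
associated point in $V$.  Hence $R^{i}\rho_{*}I_{n}=0$.  This completes the
proof of Theorem~\ref{thmmmp}, and with it the proof of the Localization
Theorem.

\end{document}
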